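\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{qu}{Question}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphlem}{Lemma}
\renewcommand{\thealphlem}{\Alph{alphlem}}
\newcommand{\disc}{{\rm disc}}
\newcommand{\cF}{{\cal F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}
\begin{center}
{\Large \bf On The Beck--Fiala Theorem for Non-Additive Functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Alishahi and Hajiabolhassan (2015)~\cite{AH} studied matching graphs by combining
Tucker's Lemma with edge colorings that alternate along an Eulerian tour and so
nearly halve every degree. The Beck--Fiala Theorem extends such halving to all
sparse set systems. Its proof is linear-algebraic, and it has been an open problem
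whether it holds for set functions that are not additive. In this paper, we show
that it does, by means of a Tucker-type lemma for the cube. If each element changes
at most $t$ functions of a family, each by at most one, then the ground set has a
partition into two parts on which every function differs by at most $t$. The bound
$2t$ holds for $k$ parts whenever $k$ is a prime power. In particular, we replace
the constant $2$ in the vector form of the Beck--Fiala Theorem by the optimal
constant $1$, and we obtain consensus divisions for monotone valuations whose error
does not depend on the number of agents.
\end{abstract}

\section{Introduction}
Color the edges of a graph red and blue alternately along an Eulerian tour. Then
the red and blue degrees of each vertex are almost equal. Alishahi and
Hajiabolhassan~\cite{AH} joined this balancing property to Tucker's Lemma, in the
form of a bound on alternating sign vectors, and determined the chromatic number
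of many matching graphs. In this paper, we use alternating sign vectors to prove
the balancing property itself, in a setting where neither tours nor linear algebra
are available.

An edge is counted in two degrees. More generally, Beck and Fiala~\cite{BF} proved
that if each element lies in at most $t$ sets of a set system, then some
$2$-coloring of the elements has imbalance at most $2t-1$ on every set. This was
improved to $2t-3$ for $t\geq 3$ in~\cite{BH} and to $2t-\log^* t$ for large $t$
in~\cite{Bukh}. For $n$ elements, Banaszczyk~\cite{Ban} obtained the bound
$O(\sqrt{t\log n})$. A proof of the Koml\'os conjecture, which gives $O(\sqrt t)$,
has recently been announced~\cite{GFL}. All these results depend on the fact that
the number of red elements in a set is an additive function.

Motivated by fair division, Dupr\'e la Tour and Fujii~\cite{DF} and Hollender,
Manurangsi, Meka, and Suksompong~\cite{HMMS} replaced the sets by arbitrary set
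functions with bounded marginal values. They proved bounds that grow with the number
of functions. Whether the Beck--Fiala Theorem has a non-additive counterpart
remained open, see Avila, Rohwedder, and Wennmann~\cite{ARW}. For the special case
of coverage functions in which each item covers at most $t$ points in total, the
latter paper gives a constructive bound that is polynomial in $t$, in the number of
colors, and in $\log n$. To our knowledge, no bound depending on $t$ alone was known
for general functions. We solve this problem, with the bound $t$ for two colors and
the bound $2t$ for any prime power number of colors. Our proofs are not algorithmic.

This paper is organized as follows. Section~\ref{secnotation} fixes the terminology
for sign vectors and discrepancy, and recalls the earlier bounds. In
Section~\ref{secmain}, we first prove a Tucker-type lemma for the cube and deduce
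the theorem for two colors. For set systems, it gives the bound $t-1$ whenever
$t\geq 4$, and this is exact for $t=4$. Next, we treat more colors. Finally, we
apply the results to the division of indivisible goods.

\section{Notations and Terminologies}\label{secnotation}
We write $[n]=\{1,\ldots,n\}$, where $n\geq 1$. For a set $I$ of positive integers,
let $\pm I=\{i,-i:\ i\in I\}$. The symmetric difference of $S$ and $T$ is denoted by
$S\triangle T$. A {\it $k$-partition} of $[n]$ is a list $(S_1,\ldots,S_k)$ of
pairwise disjoint, possibly empty, sets whose union is $[n]$. A vector
$x\in\{-1,+1\}^n$ encodes the $2$-partition formed by $x^+=\{u:\ x_u=+1\}$ and
$x^-=\{u:\ x_u=-1\}$.

\subsection{Alternating Sign Vectors}
A {\it sign vector} is a vector $X$ with entries in $\{-1,0,+1\}$, and $|X|$ is the
number of its nonzero entries. We call $X\neq 0$ {\it alternating} if its nonzero
entries, read from left to right, alternate in sign. It is {\it positive alternating}
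if, in addition, the first of them is $+1$. We write $Y\prec X$ if $Y$ is obtained
from $X$ by replacing one nonzero entry by zero.

Sign vectors will play two roles. First, $X\in\{-1,0,+1\}^n$ defines the {\it face}
$$F_X=\{x\in\{-1,+1\}^n:\ x_u=X_u \mbox{ whenever } X_u\neq 0\}$$
of the cube. Its set of {\it free coordinates} is $U(F_X)=\{u:\ X_u=0\}$, and its
dimension is $|U(F_X)|$. The facets of $F_Y$ are the faces $F_X$ with $Y\prec X$.
Second, a {\it signed set} is a subset of $\pm[m]$ that contains no pair $\{i,-i\}$.
We identify it with a sign vector of length $m$, so that we may speak of alternating
signed sets.

The following observation is the counting step in Fan's generalization of Tucker's
Lemma. We include its short proof.

\begin{alphlem}\label{fan}{\rm \cite{Fan}}
Let $X$ be a sign vector with $|X|\geq 2$. The number of positive alternating
vectors $Y\prec X$ is odd if and only if $X$ is alternating.
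\end{alphlem}
\begin{proof}
Suppose that $X$ is alternating. Deleting an inner nonzero entry destroys the
alternation. Deleting the first or the last one preserves it, and exactly one of
these two results is positive alternating. Now suppose that $X$ has two equal
consecutive nonzero entries. An alternating $Y\prec X$ must omit one of them, and
both choices leave the same sequence of signs. Hence, the number is $0$ or $2$.
\end{proof}

\subsection{Non-Additive Discrepancy}
For a function $f:2^{[n]}\longrightarrow\RR$, the {\it influence} of $u\in[n]$ on $f$ is
$$a_u(f)=\max_{S\subseteq[n]}|f(S\cup\{u\})-f(S)|.$$
Changing one element at a time shows that
\begin{equation}\label{lip}
|f(S)-f(T)|\leq\sum_{u\in S\triangle T}a_u(f)\qquad\mbox{for all } S,T\subseteq[n].
\end{equation}
Let $\cF=(f_1,\ldots,f_m)$ be a family of such functions. Its {\it degree} and its
{\it $k$-color discrepancy} are, respectively,
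$$\Delta(\cF)=\max_{u\in[n]}\sum_{i=1}^m a_u(f_i)\qquad\mbox{and}\qquad
\disc_k(\cF)=\min_{(S_1,\ldots,S_k)}\ \max_{i,j,l}|f_i(S_j)-f_i(S_l)|,$$
where the minimum is over all $k$-partitions of $[n]$. We say that $\cF$ is
{\it $t$-sparse} if all influences are at most $1$ and each element has nonzero
influence on at most $t$ functions. In this case, $\Delta(\cF)\leq t$.

A function is {\it additive} if $f(S)=\sum_{u\in S}f(\{u\})$ for every $S$. A set
system $E_1,\ldots,E_m$ gives the additive functions $f_i(S)=|S\cap E_i|$, and then
$\Delta$ and $\disc_2$ are its usual maximum degree and discrepancy. We quote the
next two theorems only for comparison.

\begin{alphthm}\label{beckfiala}{\rm \cite{BF}}
If all members of $\cF$ are additive, then $\disc_2(\cF)\leq 2\Delta(\cF)$.
\end{alphthm}

\begin{alphthm}{\rm \cite{DF}, and \cite{HMMS} for $k=2$.}
If $k$ is a prime power and $\cF$ consists of $m$ functions with all influences at
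most $1$, then $\disc_k(\cF)=O(\sqrt{m\log(mk)})$.
\end{alphthm}

\section{Sparse Families of Functions}\label{secmain}
In Subsection~\ref{subtwo}, we deal with two colors by an elementary parity
argument. In Subsection~\ref{submany}, we pass to more colors with the help of
equivariant cohomology. Subsection~\ref{subfair} concerns monotone functions with
unbounded influences.

\subsection{A Generalization of the Beck--Fiala Theorem}\label{subtwo}
Tucker's Lemma finds one pair of opposite labels on an edge of a triangulation. On
the cube, such an edge need not exist. The next lemma finds instead a face that has
at least as many opposite pairs as free coordinates. Its proof follows the
chain-level treatment of Fan's Lemma, see~\cite{Fan,Ziegler}. The idea of sending
a face to the zero chain when its labels span too small a dimension is borrowed
from the proof of Norine's conjecture by Wu and Yang~\cite{WY}.

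\begin{lem}\label{cube}
Let $\lambda:\{-1,+1\}^n\longrightarrow\pm[m]$ satisfy $\lambda(-x)=-\lambda(x)$ for
every $x$. Then there are a face $F$ and a nonempty set $I\subseteq[m]$ such that
$$\lambda(F)=\pm I\qquad\mbox{and}\qquad |I|\geq |U(F)|.$$
\end{lem}
\begin{proof}
Suppose that there is no such face. A {\it chain} is a formal sum, with coefficients
in $\FF_2$, of faces or of signed sets. For a face $F$ of positive dimension,
$\partial F$ is the sum of its facets. For a signed set $\sigma$, put
$\partial\sigma=\sum_{\ell\in\sigma}(\sigma\setminus\{\ell\})$, where the empty set
is allowed as a term. A bar over a face or a chain denotes the reversal of all signs.
Let $K(F)$ be the family of signed sets contained in $\lambda(F)$.

We first check the following filling property. {\it If $F$ has dimension $s\geq 1$
and $z$ is a sum of $s$-element members of $K(F)$ with $\partial z=0$, then
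$z=\partial w$ for some sum $w$ of $(s+1)$-element members of $K(F)$.} Indeed, if
some $\ell\in\lambda(F)$ has $-\ell\notin\lambda(F)$, then $K(F)$ is a cone with apex
$\ell$, and we take
$$w=\sum_{\sigma\in z,\ \ell\notin\sigma}(\sigma\cup\{\ell\}).$$
Otherwise, $\lambda(F)=\pm I$ for some $I$, and our assumption gives $|I|<s$. Then
$K(F)$ has no member with $s$ elements. Hence $z=0$, and we take $w=0$.

Next, for each face $F$ of dimension $s\leq n-1$, we define a sum $\psi(F)$ of
$(s+1)$-element members of $K(F)$, and we extend $\psi$ linearly. We require that
\begin{equation}\label{chainmap}
\psi(\overline F)=\overline{\psi(F)},\qquad\mbox{and}\qquad
\partial\psi(F)=\psi(\partial F)\ \mbox{ if } s\geq 1.
\end{equation}
For a vertex $x$, let $\psi(x)=\{\lambda(x)\}$. Let $s\geq 1$, and assume that $\psi$
is defined in smaller dimensions. The chain $z=\psi(\partial F)$ consists of members
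of $K(F)$. Moreover, $\partial z=0$. For $s=1$, this holds because an edge has two
ends, and for $s\geq 2$, because $\partial\partial F=0$. Since $F$ is not the whole
cube, we have $F\neq\overline F$. Choose one face $F$ from each pair
$\{F,\overline F\}$, let $\psi(F)$ be a filling of $\psi(\partial F)$, and put
$\psi(\overline F)=\overline{\psi(F)}$. Then (\ref{chainmap}) holds for both faces.

Now we apply Lemma~\ref{fan} twice. For $0\leq d\leq n-1$, let $h_d$ be the sum of
the faces $F_Y$ such that $Y$ is positive alternating and $|Y|=n-d$. For $d\geq 1$,
the coefficient of $F_X$ in $\partial h_d$, where $|X|=n-d+1$, is the number of
positive alternating vectors $Y\prec X$. Therefore,
\begin{equation}\label{hemi}
\partial h_d=h_{d-1}+\overline{h_{d-1}}\qquad(1\leq d\leq n-1).
\end{equation}
For a chain $c$ of signed sets, let $\alpha(c)\in\FF_2$ count its positive
alternating terms, and let $\beta(c)=\alpha(c)+\alpha(\overline c)$ count all its
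alternating terms. If every term of $c$ has at least two elements, then
Lemma~\ref{fan} gives $\beta(c)=\alpha(\partial c)$. By (\ref{chainmap}) and
(\ref{hemi}), for $1\leq d\leq n-1$ we obtain
$$\beta(\psi(h_d))=\alpha(\psi(\partial h_d))
=\alpha(\psi(h_{d-1}))+\alpha\big(\overline{\psi(h_{d-1})}\big)=\beta(\psi(h_{d-1})).$$
The chain $h_0$ is a single vertex, so $\beta(\psi(h_0))=1$. Consequently,
$\psi(h_{n-1})\neq 0$, and the image of $\lambda$ contains a signed set with $n$
elements. This image is closed under negation, so it equals $\pm I$ with
$|I|\geq n$. Thus the whole cube is a face of the required kind, a contradiction.
\end{proof}

Beck and Fiala observed that the functions which depend heavily on a set of
coordinates are fewer than the coordinates in that set. We combine their double
counting with Lemma~\ref{cube}.

\begin{thm}\label{main}
For every family $\cF$ of real functions on $2^{[n]}$, we have
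$$\disc_2(\cF)\leq\Delta(\cF).$$
In particular, every $t$-sparse family has $2$-color discrepancy at most $t$.
\end{thm}
\begin{proof}
Write $\Delta=\Delta(\cF)$ and $g_i(x)=f_i(x^+)-f_i(x^-)$, so that $g_i(-x)=-g_i(x)$.
Suppose that for every $x\in\{-1,+1\}^n$ there is an $i$ with $|g_i(x)|>\Delta$. Take
the least such $i$, and let $\lambda(x)$ be $i$ or $-i$ according to the sign of
$g_i(x)$. Then $\lambda(-x)=-\lambda(x)$. Let $F$ and $I$ be given by
Lemma~\ref{cube}, and put $U=U(F)$.

For each $i\in I$, there are $x,y\in F$ with $g_i(x)>\Delta$ and $g_i(y)<-\Delta$.
Since $x^+\triangle y^+=x^-\triangle y^-\subseteq U$, inequality (\ref{lip}) yields
$$2\Delta<g_i(x)-g_i(y)\leq 2\sum_{u\in U}a_u(f_i).$$
Summing over $i\in I$, we get
$$|I|\Delta<\sum_{u\in U}\sum_{i\in I}a_u(f_i)\leq|U|\Delta\leq|I|\Delta,$$
which is a contradiction.
\end{proof}

Equality holds for one function on one element. It also holds for the edges of a
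triangle, where $\Delta=2$, and for the lines of the Fano plane, where $\Delta=3$.

The case $t=2$ extends the balancing property of Eulerian tours. Give each vertex of
a graph an arbitrary function of its incident edges, with influences at most $1$.
Then the edges can be colored red and blue so that the red and blue values differ by
at most $2$ at every vertex. For coverage functions in which each item covers at most
$t$ points in total, the degree is at most $t$, so the theorem also gives a bound
free of $n$ in the setting of~\cite{ARW}.

For additive functions, we obtain Theorem~\ref{beckfiala} with the best possible
constant.

\begin{cor}
For all $v_1,\ldots,v_n\in\RR^m$, there are signs $x_1,\ldots,x_n\in\{-1,+1\}$ such that
$$\Big\|\sum_{u=1}^n x_uv_u\Big\|_\infty\leq\max_{u\in[n]}\|v_u\|_1.$$
\end{cor}
\begin{proof}
Apply Theorem~\ref{main} to the coordinates of $\sum_{u\in S}v_u$.
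\end{proof}

For set systems, one more unit can be saved by the following result.

\begin{alphthm}\label{regular}{\rm \cite{Thomassen}, see also \cite{HY}.}
For $t\geq 4$, the vertices of every $t$-regular $t$-uniform hypergraph can be
$2$-colored with no monochromatic hyperedge.
\end{alphthm}

The same holds for $t$-uniform hypergraphs of maximum degree at most $t$. To see this,
take $t$ disjoint copies of the hypergraph, and for each vertex of degree less than
$t$, add a hyperedge consisting of its $t$ copies. Repeating this step embeds the
hypergraph in a $t$-regular one.

\begin{cor}\label{sets}
For every integer $t\geq 4$, a set system of maximum degree at most $t$ has
discrepancy at most $t-1$. In particular, the largest discrepancy of a set system
of maximum degree at most $4$ is exactly $3$.
\end{cor}
\begin{proof}
Let $E_1,\ldots,E_m$ be the sets, and put $g_i(x)=\sum_{u\in E_i}x_u$. Suppose that
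every $x$ has $|g_i(x)|\geq t$ for some $i$. Define $\lambda(x)$ by the least such $i$
and the sign of $g_i(x)$. Let $F$ and $I$ be given by Lemma~\ref{cube}, and put
$U=U(F)$. For $i\in I$, the function $g_i$ takes on $F$ a value at least $t$ and a
value at most $-t$. Hence $|E_i\cap U|\geq t$, and
$$t|I|\leq\sum_{i\in I}|E_i\cap U|\leq t|U|\leq t|I|.$$
It follows that $|E_i\cap U|=t$ for each $i\in I$, and that the fixed coordinates of
$F$ contribute $0$ to $g_i$. So, for $x\in F$ and $i\in I$, we have $|g_i(x)|\geq t$
only if $x$ is constant on $E_i\cap U$. Every $x\in F$ has its label in $\pm I$.
Therefore, the hypergraph $\{E_i\cap U:\ i\in I\}$ has a monochromatic hyperedge
under every $2$-coloring of $U$. It is $t$-uniform and has maximum degree at most
$t$, contrary to Theorem~\ref{regular} and the remark after it. The Fano plane gives
the lower bound in the last assertion.
\end{proof}

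Corollary~\ref{sets} is of interest only for small $t$, in view of the $O(\sqrt t)$
bound for additive functions announced in~\cite{GFL}.

\subsection{More Than Two Colors}\label{submany}
Throughout this subsection, $p$ is a prime, $G=(\mathbb{Z}_p)^r$ with $r\geq 1$, and
all homology and cohomology groups have coefficients in $\FF_p$. We use reduced
homology with the convention that $\widetilde H_{-1}(Y)=0$ exactly when $Y$ is
nonempty.

Fix a free resolution $P$ of $\FF_p$ over $\FF_p[G]$. For a nonnegatively graded
complex $M$ of $\FF_p[G]$-modules, $H_G^*(M)$ is the cohomology of
${\rm Hom}_G(P\otimes M,\FF_p)$. It is invariant under equivariant
quasi-isomorphisms. For the singular chain complex $S_*(Y)$ of a $G$-space $Y$, it is
the Borel cohomology $H_G^*(Y)$. If $G$ acts trivially on $Y$, then
$H_G^*(Y)=H^*(G)\otimes H^*(Y)$. We need the following consequence of Borel's
localization theorem. Its use for prime powers goes back, in combinatorics, to the
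topological Tverberg theorem, see~\cite{Volovikov}.

\begin{alphthm}\label{borel}{\rm \cite[Chapter III, Section 3]{tD}}
Let $Y$ be a finite $G$-CW complex with fixed point set $Y^G$. For every
$w\in H_G^*(Y^G)$, there is a nonzero $e\in H^*(G)$ such that $ew$ lies in the image
of the restriction map $H_G^*(Y)\longrightarrow H_G^*(Y^G)$.
\end{alphthm}

The next lemma is the standard acyclic carrier argument. We give the proof because
our carriers are acyclic only in high degrees.

\begin{lem}\label{carrier}
Let $G$ act on a finite polytopal complex $Z$ by permuting its cells, let $Z'$ be an
invariant subcomplex, and let $\Sigma$ be a $G$-space. Suppose that each closed cell
$C$ of $Z$ is assigned a subspace $Y(C)\subseteq\Sigma$ such that
\begin{enumerate}
\item[{\rm (a)}] $Y(gC)=gY(C)$ for $g\in G$, and $Y(C')\subseteq Y(C)$ for $C'\subseteq C$;
\item[{\rm (b)}] $\widetilde H_q(Y(C))=0$ for all $q\geq\dim C-1$.
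\end{enumerate}
If $\iota:Z'\longrightarrow\Sigma$ is an equivariant continuous map with
$\iota(C)\subseteq Y(C)$ for all cells $C$ of $Z'$, then
$\iota^*:H_G^*(\Sigma)\longrightarrow H_G^*(Z')$ factors through the restriction map
$H_G^*(Z)\longrightarrow H_G^*(Z')$.
\end{lem}
\begin{proof}
Let $C_*(Z)$ be the cellular chain complex. Under the diagonal action,
$P\otimes C_*(Z)$ is free over $\FF_p[G]$. A basis is formed by the elements
$b\otimes C$, where $b$ runs over an $\FF_p[G]$-basis of $P$ and $C$ over all cells,
each with a chosen orientation.

We construct an equivariant, augmentation-preserving chain map
$\psi:P\otimes C_*(Z)\longrightarrow S_*(\Sigma)$ that is {\it carried by $Y$},
meaning that $\psi(P\otimes C)\subseteq S_*(Y(C))$ for each $C$. Augment both
complexes, let $\psi$ be the identity in degree $-1$, and proceed by induction on the
degree. If $b\otimes C$ has degree $q+1$, then $q\geq\dim C-1$. By (a) and induction,
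$\psi(\partial(b\otimes C))$ is a reduced $q$-cycle in $Y(C)$. By (b), it bounds a
chain in $Y(C)$, and we take this chain as $\psi(b\otimes C)$.

Any two such maps $\psi$ and $\psi'$ are equivariantly chain homotopic. Indeed, if a
homotopy $\eta$ carried by $Y$ is defined in lower degrees, then
$(\psi-\psi'-\eta\partial)(b\otimes C)$ is a reduced cycle in $Y(C)$ of degree at
least $\dim C$. It bounds a chain in $Y(C)$, which we take as $\eta(b\otimes C)$.

The same construction, with each cell as its own carrier, gives an equivariant map
$\kappa:P\otimes C_*(Z)\longrightarrow S_*(Z)$. Forgetting the action, it is homotopic,
through chains carried by the cells, to the augmentation of $P$ tensored with the
usual subdivision map. Thus $\kappa$ and its restriction $\kappa'$ to $Z'$ are
quasi-isomorphisms. On $P\otimes C_*(Z')$, both $\psi$ and $\iota_\#\kappa'$ are
carried by $Y$, so they are equivariantly chain homotopic. Hence $\iota^*$ is
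$(\kappa^*)^{-1}\psi^*:H_G^*(\Sigma)\longrightarrow H_G^*(Z)$ followed by the
restriction to $Z'$.
\end{proof}

Comparing the $k$ parts with one another directly would cost a factor depending on
$k$. To avoid this, we compare each part with a threshold and treat the thresholds as
additional coordinates. We state the result in a form that also covers the
valuations of Subsection~\ref{subfair}.

\begin{lem}\label{threshold}
Let $k$ be a prime power and $t>0$. For $i\in[m]$ and $u\in[n]$, let $a_{iu}\geq 0$,
and assume that $\sum_{i=1}^m a_{iu}\leq t$ for every $u$. Let
$b_i,c_i:2^{[n]}\longrightarrow\RR$ be functions such that, for all $i$, $S$, and $T$,
\begin{equation}\label{far}
b_i(S)>c_i(T)\quad\Longrightarrow\quad\sum_{u\in S\triangle T}a_{iu}>2t.
\end{equation}
Then there is a $k$-partition $(S_1,\ldots,S_k)$ of $[n]$ with
$b_i(S_j)\leq c_i(S_l)$ for all $i$, $j$, and $l$.
\end{lem}
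\begin{proof}
Suppose that no such partition exists. On the values of the functions $b_i$ and $c_i$,
only the order matters. So we may assume that all these values lie in
$\{1,\ldots,N-1\}$ for some integer $N\geq 2$.

Write $k=p^r$, and index the parts by the elements of $G=(\mathbb{Z}_p)^r$. Let $D$ be
the simplex with vertex set $G$, on which $G$ acts by translation. A vertex $x$ of
$D^n$ encodes the partition with parts $S_j(x)=\{u:\ x_u=j\}$, and
$S_{g+j}(gx)=S_j(x)$. A face $F$ of $D^n$ is given by nonempty sets
$A_1,\ldots,A_n\subseteq G$. Its vertices are the $x$ with $x_u\in A_u$ for all $u$,
and $\dim F=\sum_u(|A_u|-1)$. Subdivide the box $B=[0,N]^m$ into unit cubes, let $G$
act trivially on it, and put
$$Z=D^n\times B\qquad\mbox{and}\qquad Z'=D^n\times\partial B.$$
Let $\Sigma$ be the boundary of the cross-polytope with vertices $\pm e_{ij}$, where
$(e_{ij})$ is the standard basis of $\RR^{[m]\times G}$. The group acts on $\Sigma$ by
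$ge_{ij}=e_{i,g+j}$.

To each vertex $(x,y)$ of $Z$, assign the set of labels
$$L(x,y)=\{+e_{ij}:\ b_i(S_j(x))>y_i\}\cup\{-e_{ij}:\ c_i(S_j(x))<y_i\}.$$
This set is nonempty, since otherwise $b_i(S_j(x))\leq y_i\leq c_i(S_l(x))$ for all
$i$, $j$, and $l$. For a cell $C$, let $L(C)$ be the union of the label sets of its
vertices, and let $Y(C)$ be the subcomplex of $\Sigma$ induced by $L(C)$. Condition (a)
of Lemma~\ref{carrier} is clear.

We verify condition (b). Let $C=F\times E$, where $F$ is given by $A_1,\ldots,A_n$ and
$E$ is a cell of $B$. If $L(C)$ contains a label but not its negative, then $Y(C)$ is
a cone, and we are done. Otherwise, $L(C)$ consists of $\nu\geq 1$ opposite pairs, and
$Y(C)$ is a sphere of dimension $\nu-1$. Consider one such pair $\pm e_{ij}$. There
are vertices $(x,y)$ and $(x',y')$ of $C$ with
$$b_i(S_j(x))>y_i\qquad\mbox{and}\qquad c_i(S_j(x'))<y'_i\leq y_i+1.$$
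As these numbers are integers, $b_i(S_j(x))>c_i(S_j(x'))$. Also,
$S_j(x)\triangle S_j(x')$ is contained in
$$U_j=\{u:\ j\in A_u \mbox{ and } |A_u|\geq 2\}.$$
Thus (\ref{far}) gives $\sum_{u\in U_j}a_{iu}>2t$. Summing over the $\nu$ pairs, we get
$$2t\nu<\sum_{j\in G}\sum_{u\in U_j}\sum_{i=1}^m a_{iu}
\leq t\sum_{u:\,|A_u|\geq 2}|A_u|\leq 2t\dim F.$$
Hence $\nu-1\leq\dim C-2$, and (b) follows.

Next, we define the map $\iota$. For $s\in[0,N]$, put
$\theta(s)=\max\{0,1-s\}-\max\{0,s-N+1\}$. For a point $(x,y)$ of $Z'$, let
$\iota(x,y)$ be the positive multiple of
$$\sum_{i=1}^m\theta(y_i)\sum_{j\in G}e_{ij}$$
that lies on $\Sigma$. This vector is nonzero, because some $y_i$ is $0$ or $N$. Let
$C$ be a cell of $Z'$ containing $(x,y)$. If $\theta(y_i)>0$, then $C$ has a vertex
whose $i$th threshold is $0$, and so $+e_{ij}\in L(C)$ for all $j$. If
$\theta(y_i)<0$, then $C$ has a vertex whose $i$th threshold is $N$, and so
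$-e_{ij}\in L(C)$ for all $j$. Therefore, $\iota(C)\subseteq Y(C)$.

The map $\iota$ does not depend on $x$, and its values lie in $\Sigma^G$, so it is
equivariant. The space $\Sigma^G$ is a sphere of dimension $m-1$. Replacing
$\theta(y_i)$ by $N/2-y_i$ along a straight line gives a homotopy from $\iota$ to a
radial homeomorphism $\partial B\longrightarrow\Sigma^G$, composed with the projection
$Z'\longrightarrow\partial B$. Indeed, at a coordinate with $y_i\in\{0,N\}$, the two
expressions are nonzero and have the same sign. Since $D^n$ contracts equivariantly
to its barycenter, $\iota$ identifies $H_G^*(Z')$ with
$$H_G^*(\Sigma^G)=H^*(G)\otimes H^*(S^{m-1}).$$
Moreover, $Z$ is equivariantly contractible, so the image of $H_G^*(Z)$ in this ring
is $H^*(G)\otimes 1$. By Lemma~\ref{carrier}, the image of the restriction
$H_G^*(\Sigma)\longrightarrow H_G^*(\Sigma^G)$ is contained in $H^*(G)\otimes 1$.

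Finally, choose $\omega\in H^{m-1}(S^{m-1})$ that is not a multiple of $1$. This is
possible also for $m=1$. By Theorem~\ref{borel}, the image contains $e\otimes\omega$
for some $e\neq 0$, a contradiction.
\end{proof}

\begin{thm}\label{many}
For every prime power $k$ and every family $\cF$ of real functions on $2^{[n]}$, we have
$$\disc_k(\cF)\leq 2\Delta(\cF).$$
\end{thm}
\begin{proof}
If $\Delta(\cF)=0$, then all the functions are constant. Otherwise, put
$t=\Delta(\cF)$, $a_{iu}=a_u(f_i)$, $b_i=f_i-2t$, and $c_i=f_i$. Then (\ref{far})
follows from (\ref{lip}), and Lemma~\ref{threshold} gives the required partition.
\end{proof}

\subsection{Consensus Division}\label{subfair}
Consider $n$ indivisible goods and $m$ agents. Agent $i$ has a {\it monotone valuation}
$v_i:2^{[n]}\longrightarrow\RR$, that is, $v_i(S)\leq v_i(T)$ whenever $S\subseteq T$.
A good $u$ is {\it relevant} to agent $i$ if $a_u(v_i)>0$. Thus $v_i(S)$ depends only
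on the goods of $S$ that are relevant to $i$. A $k$-partition $(S_1,\ldots,S_k)$ is a
{\it consensus division up to $c$ goods} if, for all $i$, $j$, and $l$, there is a set
$R\subseteq S_j$ with $|R|\leq c$ and $v_i(S_j\setminus R)\leq v_i(S_l)$.

For $k=2$, it was shown in~\cite{HMMS} that $c=O(\sqrt{m\log m})$ can always be
achieved. When each good matters to few agents, the dependence on $m$ disappears.

\begin{thm}\label{fair}
Let $t$ be a positive integer. Suppose that all valuations are monotone and that each
good is relevant to at most $t$ agents.
\begin{enumerate}
\item[{\rm (a)}] There is a consensus division into two parts up to $t$ goods.
\item[{\rm (b)}] For every prime power $k$, there is a consensus division into $k$
parts up to $2t$ goods.
\end{enumerate}
\end{thm}
\begin{proof}
Let $E_i$ be the set of goods relevant to agent $i$.

(a) Say that agent $i$ {\it strongly prefers} $S$ to $T$ if $v_i(S\setminus R)>v_i(T)$
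for every $R\subseteq S$ with $|R|\leq t$. Suppose that for each $x\in\{-1,+1\}^n$,
some agent strongly prefers one of $x^+$ and $x^-$ to the other. For the least such
agent $i$, put $\lambda(x)=i$ if the preferred part is $x^+$, and $\lambda(x)=-i$
otherwise. Let $F$ and $I$ be given by Lemma~\ref{cube}, and put $U=U(F)$.

Fix $i\in I$, and choose $x,y\in F$ with $\lambda(x)=i$ and $\lambda(y)=-i$. Set
$R=E_i\cap x^+\cap y^-$, so that $R\subseteq E_i\cap U$. The relevant goods of
$x^+\setminus R$ lie in $y^+$, and those of $y^-\setminus R$ lie in $x^-$. If
$|R|\leq t$, then
$$v_i(y^+)\geq v_i(x^+\setminus R)>v_i(x^-)\geq v_i(y^-\setminus R)>v_i(y^+),$$
which is impossible. Hence $|E_i\cap U|>t$ for every $i\in I$. Consequently,
$$t|I|<\sum_{i\in I}|E_i\cap U|\leq t|U|\leq t|I|,$$
a contradiction.

(b) Let $a_{iu}=1$ for $u\in E_i$ and $a_{iu}=0$ otherwise. Put $c_i=v_i$ and
$$b_i(S)=\min\{v_i(S\setminus R):\ R\subseteq S,\ |R|\leq 2t\}.$$
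If $|E_i\cap(S\triangle T)|\leq 2t$, then the choice $R=E_i\cap(S\setminus T)$ shows
that $b_i(S)\leq c_i(T)$. Thus (\ref{far}) holds, and the assertion follows from
Lemma~\ref{threshold}.
\end{proof}

Theorem~\ref{main} is sharp in terms of the degree. For $t$-sparse families and large
$t$, however, we only know that the worst discrepancy lies between the order
$\sqrt t$, which Hadamard matrices attain, and $t$. Also, the prime power assumption
is essential to our proof of Lemma~\ref{threshold}. We leave the following questions
open.

\begin{qu}
Does every $t$-sparse family $\cF$ satisfy $\disc_2(\cF)=O(\sqrt t)$?
\end{qu}

\begin{qu}
If $k$ is not a prime power, is $\disc_k(\cF)$ bounded by a function of $k$ and
$\Delta(\cF)$?
\end{qu}

\begin{thebibliography}{99}
\bibitem{AH} M.~Alishahi and H.~Hajiabolhassan.
On the chromatic number of matching graphs. arXiv:1507.08456, 2015.

\bibitem{ARW} T.~R. Avila, L.~Rohwedder, and L.~Wennmann.
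Non-additive discrepancy: coverage functions in a Beck--Fiala setting. Preprint, 2026.

\bibitem{Ban} W.~Banaszczyk.
Balancing vectors and Gaussian measures of $n$-dimensional convex bodies.
{\it Random Structures Algorithms}, 12:351--360, 1998.

\bibitem{BF} J.~Beck and T.~Fiala.
``Integer-making'' theorems. {\it Discrete Appl. Math.}, 3:1--8, 1981.

\bibitem{BH} D.~Bednarchak and M.~Helm.
A note on the Beck--Fiala theorem. {\it Combinatorica}, 17:147--149, 1997.

\bibitem{Bukh} B.~Bukh.
An improvement of the Beck--Fiala theorem.
{\it Combin. Probab. Comput.}, 25:380--398, 2016.

\bibitem{tD} T.~tom Dieck.
{\it Transformation Groups}. de Gruyter, Berlin, 1987.

\bibitem{DF} M.~Dupr\'e la Tour and K.~Fujii.
Discrepancy and fair division for non-additive valuations. Preprint, 2025.

\bibitem{Fan} K.~Fan.
A generalization of Tucker's combinatorial lemma with topological applications.
{\it Ann. of Math. (2)}, 56:431--437, 1952.

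\bibitem{GFL} S.~Guo, E.~X. Fang, and J.~Lu.
Vector balancing via directional total variation. Preprint, 2026.

\bibitem{HY} M.~A. Henning and A.~Yeo.
2-colorings in $k$-regular $k$-uniform hypergraphs.
{\it European J. Combin.}, 34:1192--1202, 2013.

\bibitem{HMMS} A.~Hollender, P.~Manurangsi, R.~Meka, and W.~Suksompong.
Discrepancy beyond additive functions with applications to fair division.
In {\it Innovations in Theoretical Computer Science (ITCS)}, 2026.

\bibitem{Thomassen} C.~Thomassen.
The even cycle problem for directed graphs.
{\it J. Amer. Math. Soc.}, 5:217--229, 1992.

\bibitem{Volovikov} A.~Yu. Volovikov.
On a topological generalization of the Tverberg theorem.
{\it Math. Notes}, 59:324--326, 1996.

\bibitem{WY} H.~Wu and N.~Yang.
A chain-level Borsuk--Ulam obstruction proof of Norine's antipodal-coloring conjecture.
arXiv:2607.19276, 2026.

\bibitem{Ziegler} G.~M. Ziegler.
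Generalized Kneser coloring theorems with combinatorial proofs.
{\it Invent. Math.}, 147:671--691, 2002.
\end{thebibliography}
\end{document}
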